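# The logarithmic factor in the widths of $B_p^N$ in $\ell_\infty^N$ for $1<p<2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The orders of the Kolmogorov widths of the balls $B_p^N$ are known except in $\ell_\infty^N$ for $p<2$. We show that, for $2m\le N\le m^{O(1)}$, the $m$-th width in this case is $m^{-1/2}\log^{1-1/p}(eN/m)$, up to a power of the iterated logarithm. To the same accuracy we determine the Gelfand widths of the weak-$\ell_1$ ball and the number of measurements needed for uniform $(1+\varepsilon)$-approximate sparse recovery in $\ell_1$.

## 1. Results

Throughout, $N\ge 2m$ and $L=\log(eN/m)$. Constants $c,C>0$ are absolute unless they carry a subscript. The Gelfand width is
$$d^m(K,\ell_q^N)=\inf_{A\in\mathbb R^{m\times N}}\ \sup_{x\in K\cap\ker A}\|x\|_q .$$
For $1/p+1/q=1$, the Kolmogorov width $d_m(B_p^N,\ell_\infty^N)$ equals $d^m(B_1^N,\ell_q^N)$ by duality. We use the size condition
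$$(\log L)^3\le\log m. \tag{R}$$
For large $m$, it holds whenever $N$ is polynomial or quasi-polynomial in $m$.

### The classical width problem

The work of Kashin [K], Gluskin [G1] and Garnaev–Gluskin [GG] determines the orders of the Kolmogorov widths of finite-dimensional balls, with one exception: $d_m(B_p^N,\ell_\infty^N)$ for $1\le p<2$. See [V] for a recent statement of this, and [FPRU, §1.1] for the Gelfand formulation.

By [GG], some $m\times N$ matrix $A$ satisfies
$$\|x\|_2\le C\sqrt{L/m}\,\|x\|_1\qquad(x\in\ker A). \tag{1}$$
Hence the exceptional widths are at most $C\sqrt{L/m}$. The known lower bounds have orders $m^{-1/2}$ and $\min(1,L/m)^{1/p}$ (see [FPRU]), together with a bound of order $\sqrt{\log N/(m\log m)}$ from the rank of perturbed identity matrices [G2, A].

For $N\le m^\lambda$ and fixed $p<2$, all these lower bounds are $O(m^{-1/2})$. This is the true order for $p=1$ (Höllig [H]). For $1<p<2$, to my knowledge, it was not known whether any logarithmic factor is present.

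**Theorem 1.** Let $1\le p\le2$, $1/p+1/q=1$ and $2m\le N\le m^\lambda$. Then
$$\frac{c_\lambda}{\log^9(eL)}\,\frac{L^{1/q}}{\sqrt m}\ \le\ d_m(B_p^N,\ell_\infty^N)=d^m(B_1^N,\ell_q^N)\ \le\ C_\lambda\frac{L^{1/q}}{\sqrt m}.$$
The lower bound holds, with an absolute constant, for all $N\ge2m$ satisfying (R).

### Uniform sparse recovery

Let $\sigma_s(x)$ be the $\ell_1$-distance from $x$ to the $s$-sparse vectors. Suppose a matrix $A$ and a decoder $\Delta$ satisfy
$$\|x-\Delta(Ax)\|_1\le(1+\varepsilon)\sigma_s(x)\qquad\text{for all }x\in\mathbb R^N. \tag{2}$$
This is possible with $O(\varepsilon^{-2}s\log(N/s))$ rows [IR]. The best previous lower bound is $\Omega(\varepsilon^{-2}s+\varepsilon^{-1}s\log(\varepsilon N/s))$, due to Nelson, Nguyễn and Woodruff [NNW]; see also [GLPS].

**Theorem 2.** Assume (R) and $1\le s\le m/L$. For every $A\in\mathbb R^{m\times N}$ there are $0\ne x\in\ker A$ and a set $S$ with $|S|\le s$ such that
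$$\|x_S\|_1\ge\frac{c}{\log^9(eL)}\sqrt{\frac{s\min(s,L)}m}\ \|x\|_1 .$$
If also $s\ge L$, then (2) implies $m\ge c\,\varepsilon^{-2}sL/\log^{18}(eL)$.

### The weak-$\ell_1$ ball

Let $B_{1,\infty}^N$ be the unit ball of $\|x\|_{1,\infty}=\max_j jx_j^*$, where $x^*$ is the decreasing rearrangement of $|x|$. Foucart, Pajor, Rauhut and Ullrich bounded its Gelfand widths between $(L/m)^{1-1/q}$ and $L(L/m)^{1-1/q}$, and left the correct behaviour open [FPRU, Remark 3.3].

**Theorem 3.** Assume (R) and $1<q\le2$. Then
$$c\Big(\frac{L^3}{m\log^{18}(eL)}\Big)^{1-1/q}\le d^m(B_{1,\infty}^N,\ell_q^N)\le C_q\Big(\frac{L^3}m\Big)^{1-1/q}.$$

The lower bounds are the contribution of this paper. The upper bounds follow easily from known constructions. In all three problems the exponent of $L$ is determined exactly. I do not remove the powers of $\log(eL)$, and I do not settle the classical problem for superpolynomial $N$.

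### Method

We start as in the lower-bound scheme of Dirksen and Ullrich [DU], which extends that of [FPRU]. A small width gives a null space property, so structured sparse vectors remain large in an $m$-dimensional quotient space. One then shows that the quotient is too small for this.

Our test vectors are random, with $k$ levels of $n$ entries each, and loosely resemble their sparse-in-levels vectors. The argument in [DU] ends with a volume comparison, which here would give only $(L/m)^{1-1/q}$. We instead use the independence of the levels to bound the singular values of the linear part of the norming functionals.

## 2. The main proposition and its consequences

**Proposition 4.** There are absolute constants $c_0\in(0,1]$ and $k_0$ with the following property. Let $k\ge k_0$ and $n\ge1$ be integers such that
$$kn\le m,\qquad \log^3k\le\log m,\qquad N\ge e^{2k}m .$$
For every $A\in\mathbb R^{m\times N}$ there are a $kn$-sparse vector $y$ and a vector $v$ with $Ay=Av$ and
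$$\|y\|_1=\frac{c_0k}{\log^9k}\sqrt{\frac nm},\qquad\|v\|_1\le1,\qquad\|v\|_2\le\frac{e^{2k}}{\sqrt N}.$$

We enlarge $k_0$ whenever necessary. In the applications $k\le L/20$, so
$$\|v\|_2\le2e^{-0.4L}/\sqrt m. \tag{3}$$

**Proof of Theorem 2.** We begin with an elementary bound, as in [NNW]. Let $\Pi$ be the orthogonal projection onto the kernel vectors supported in $[2m]$. Its trace is at least $m$, so some $s$-set $S$ has $\sum_{i\in S}\Pi_{ii}\ge s/2$. Choose a sign vector $y$ on $S$ such that $x=\Pi y$ satisfies $\|x\|_2^2\ge s/2$. Then
$$\|x_S\|_1\ge\langle x,y\rangle=\|x\|_2^2\ge\tfrac12\sqrt{s/m}\,\|x\|_1. \tag{4}$$

Put $k=\min(s,\lfloor L/20\rfloor)$. If $k<k_0$, then (4) suffices. Otherwise apply Proposition 4 with $n=\lfloor s/k\rfloor$, and set $S=\operatorname{supp}y$ and $x=y-v$. By (3),
$$\|v_S\|_1\le2e^{-8k}\sqrt{kn/m}\le\|y\|_1/2.$$
Thus $\|x_S\|_1\ge\|y\|_1/2$. Also $\|x\|_1\le2$, because $k^2n\le Ls\le m$. The first assertion follows from $k^2n\ge s\min(s,L)/80$.

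Now assume (2). Then $\Delta(A(-x_{S^c}))=\Delta(Ax_S)=x_S$. Applying (2) to $-x_{S^c}$ gives $\|x\|_1\le(1+\varepsilon)\|x_{S^c}\|_1$. Hence $\|x_S\|_1\le\varepsilon\|x\|_1$, which gives the second assertion. ∎

**Proof of Theorem 1.** For bounded $L$, the lower bound follows from (4) with $s=1$. If $L\ge e^2$, then (R) implies $m\ge L^4$. Apply Theorem 2 with $s=\lfloor L\rfloor$ and use $\|x\|_q\ge s^{1/q-1}\|x_S\|_1$. When $N\le m^\lambda$, condition (R) can fail only for $m$ bounded in terms of $\lambda$, and then (4) suffices again.

For the upper bound we may assume $m$ is large. We use the standard Reed–Solomon matrix (see [NNW, §2]). Choose a prime $P$ with $\frac12\sqrt{m/2}\le P\le\sqrt{m/2}$. Let the columns of $A_1$ be the indicators, in $\mathbb F_P^2$, of the graphs of $N$ distinct polynomials of degree at most $4\lambda$. Two such graphs share at most $4\lambda$ points. So $A_1^TA_1x=0$ implies $\|x\|_\infty\le(4\lambda/P)\|x\|_1$.

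Add $\lfloor m/2\rfloor$ rows satisfying (1), and use $\|x\|_q\le\|x\|_2^{2/q}\|x\|_\infty^{1-2/q}$. ∎

**Proof of Theorem 3.** *Upper bound.* Write (1) as $\|x\|_2\le\delta\|x\|_1$ and put $t=\lfloor1/(4\delta^2)\rfloor$. For $x\in\ker A\cap B^N_{1,\infty}$,
$$\|x\|_2\le\tfrac12\|x\|_2+\delta\sum_{t<j\le N}j^{-1}.$$
Hence $\|x\|_2\le C\sqrt{L^3/m}$. Now take $t'=\lceil m/L^3\rceil$, which is comparable to $m/L^3$ by (R), and use
$$\|x\|_q\le (t')^{1/q-1/2}\|x\|_2+C_q(t')^{1/q-1}.$$

*Lower bound.* If $L$ is bounded, use a kernel vector with at most $m+1$ nonzero entries. Otherwise put
$$k=\lfloor L/20\rfloor,\qquad n=\lceil m\log^{18}k/(c_0kL)^2\rceil .$$
Since $m\ge L^4$, we have $s:=kn\le CmL^{-3}\log^{18}L\le m/16$. Take $y,v$ from Proposition 4 and scale both down so that $\|y\|_1=1/L$.

Write $v=v'+v''$, where $v''$ consists of the entries larger than $e^{-L/2}/m$ in absolute value. By (3), $\|v''\|_1\le4e^{-0.3L}$.

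Let $I=\lfloor L/2\rfloor$ and $m_i=2^im$ for $0\le i\le I$. Consider the polytope of vectors $u$ such that each $u_j$ lies between $0$ and $\operatorname{sign}(v'_j)/m_i$, and
$$Au=Av',\qquad\sum_j\operatorname{sign}(v_j')u_j=\|v'\|_1.$$
It contains $v'$. Choose a vertex $u^{(i)}$. At most $m+1$ of its coordinates lie strictly between their bounds, and at most $m_i$ have absolute value $1/m_i$. So it has at most $3m_i$ nonzero entries.

The sum $u=\sum_iu^{(i)}$ satisfies $\|u\|_\infty\le2/m$. For each $i$, all but $6m_i$ of its entries are at most $1/m_i$ in absolute value, and its support has size at most $6m_I$. Hence $\|u\|_{1,\infty}\le12$.

The vector $x=(I+1)(y-v'')-u$ lies in $\ker A$, and $\|x\|_{1,\infty}\le C$. On $S=\operatorname{supp}y$,
$$\|x_S\|_1\ge\tfrac12-4Le^{-0.3L}-2s/m\ge\tfrac14 .$$
Therefore $\|x\|_q\ge s^{1/q-1}/4$. ∎

## 3. Proof of Proposition 4

By enlarging the row space, we may assume that $A$ has rank $m$. Denote its columns by $a_j$ and the uniform probability measure on $[N]$ by $\nu_0$. We write $s_1\ge s_2\ge\cdots$ for singular values, $\|\cdot\|_*$ for the nuclear norm and $\mathcal I$ for mutual information. Numerical inequalities below use $k\ge k_0$.

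### 3.1. A stable measure on the columns

For a nonnegative measure $\nu$ on $[N]$, put
$$M(\nu)=\sum_j\big(\nu(j)+k^{-2}\nu_0(j)\big)a_ja_j^T .$$
Let $\operatorname{def}(\nu)$ be the number of eigenvalues of $M(\nu)$ below $1/2$. Multiplying $A$ on the left by an invertible matrix does not affect the proposition.

**Lemma 5.** After such a multiplication, there is a probability measure $\nu$ with $0<\nu\le e^k\nu_0$ and $M(\nu)=\mathrm{Id}$ that has the following property. If $J\sim\nu$, $O$ is a finite-valued random variable, and $\nu_O$ is the conditional law of $J$ given $O$, then
$$\mathbb E\operatorname{def}(\nu_O)\le48\,\frac{m\log k}{k}\,\mathcal I(J;O).$$

*Proof.* Put $\theta=8m\log k/k$, and let $\nu$ minimize
$$\Phi(\nu)=\log\det M(\nu)+\theta\,\mathrm{KL}(\nu\|\nu_0)$$
over probability measures. Comparison with $\nu_0$ gives $\theta\,\mathrm{KL}(\nu\|\nu_0)\le m\log(1+k^2)$. So $\mathrm{KL}(\nu\|\nu_0)\le3k/8$.

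The minimizer has full support, since $t\log t$ has slope $-\infty$ at $0$. Therefore
$$a_j^TM(\nu)^{-1}a_j+\theta\log(N\nu(j))$$
does not depend on $j$. Its $\nu$-average is at most $m+3\theta k/8$, which gives $N\nu(j)\le e^k$.

Replace $A$ by $M(\nu)^{-1/2}A$. This changes $\Phi$ by a constant. We have $\mathbb E\Phi(\nu_O)\ge\Phi(\nu)$ and
$$\mathbb E\,\mathrm{KL}(\nu_O\|\nu_0)=\mathrm{KL}(\nu\|\nu_0)+\mathcal I(J;O).$$
Since $\mathbb EM(\nu_O)=\mathrm{Id}$, it follows that
$$\mathbb E\big[\operatorname{tr}M(\nu_O)-m-\log\det M(\nu_O)\big]\le\theta\,\mathcal I(J;O).$$
Finally, $t-1-\log t$ is nonnegative, and exceeds $1/6$ for $t\le1/2$. ∎

Fix this $\nu$ and this normalization.

### 3.2. Norming functionals in the quotient

Let $V=\{v:\|v\|_1\le1,\ \|v\|_2\le e^{2k}/\sqrt N\}$, and let $\|\cdot\|_Q$ be the norm on $\mathbb R^m$ with unit ball $AV$. Suppose that $\varepsilon>0$ satisfies
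$$\|y\|_1\le\varepsilon\|Ay\|_Q\qquad\text{for all $kn$-sparse }y. \tag{5}$$
It suffices to prove that $\varepsilon\ge ck\sqrt{n/m}/\log^9k$.

A *level* is an element $\omega=(\sigma_u,i_u)_{u\le n}$ of $\Omega=(\{\pm1\}\times[N])^n$. Let $\mu$ be the product measure on $\Omega$ with uniform signs and indices of law $\nu$. Write $-\omega$ for the level with all signs reversed; "odd" and "even" refer to this operation. Put $a(\omega)=\sum_u\sigma_ua_{i_u}$. Then
$$\int a(\omega)a(\omega)^Td\mu\preceq n\,\mathrm{Id}. \tag{6}$$

For each $Y\in\Omega^k$ there are $w(Y)\in\mathbb R^m$ and $Z(Y)\in\mathbb R^N$ with the following properties.

* If the index $i$ occurs exactly once in $Y$, with sign $\sigma$, then $\langle w(Y),a_i\rangle=\sigma/\varepsilon$. If it occurs more than once, then $\langle w(Y),a_i\rangle=0$.
* $\|Z(Y)\|_\infty\le1$ and $\|Z(Y)-A^Tw(Y)\|_{L_2(\nu_0)}\le e^{-2k}$.

Indeed, by (5), the first condition defines a functional of norm at most one on a subspace of $(\mathbb R^m,\|\cdot\|_Q)$. Extend it by Hahn–Banach. Then $A^Tw\in V^\circ\subset B_\infty^N+e^{-2k}\sqrt N B_2^N$, which gives $Z$.

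The conditions are convex. By averaging, we may therefore assume that $w$ and $Z$ are symmetric in the $k$ levels and change sign under $Y\mapsto-Y$. Since $M(\nu)=\mathrm{Id}$ and $\nu\le e^k\nu_0$,
$$\|w\|_2^2=\|A^Tw\|_{L_2(\nu)}^2+k^{-2}\|A^Tw\|^2_{L_2(\nu_0)}\le2.$$

For $Y\sim\mu^k$, define the odd functions
$$\bar w(\omega)=\mathbb E[w(Y)\mid Y_1=\omega],\qquad z(\omega)=\mathbb E[Z(Y)\mid Y_1=\omega].$$
Jensen's and Bessel's inequalities give
$$\|z(\omega)\|_\infty\le1,\qquad\|z(\omega)-A^T\bar w(\omega)\|_{L_2(\nu_0)}\le e^{-2k},\qquad\int\|\bar w\|_2^2\,d\mu\le\frac2k. \tag{7}$$

For a weight $\gamma:\Omega\to[0,1]$, define $\Gamma_\gamma:\mathbb R^m\to L_2(\mu)$ by
$$(\Gamma_\gamma x)(\omega)=\gamma(\omega)\langle\bar w(\omega),x\rangle .$$

The number $\varepsilon\langle w(Y),a(Y_1)\rangle$ counts the entries of $Y_1$ whose index occurs only once in $Y$. So $\varepsilon\langle\bar w(\omega),a(\omega)\rangle$ lies in $[0,n]$ and has mean at least $n(1-kne^k/N)\ge3n/4$. If $\int\gamma\,d\mu\ge3/4$, then trace duality and (6) give
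$$\frac n{2\varepsilon}\le\int\gamma\,\langle\bar w,a\rangle\,d\mu\le\sqrt n\,\|\Gamma_\gamma\|_*. \tag{8}$$

### 3.3. Reduction to a singular value estimate

**Lemma 6.** For every integer $r$ with $m\log^2k/k\le r\le m$, there is a weight $\gamma_r:\Omega\to[0,1]$ such that
$$\int(1-\gamma_r)\,d\mu\le\frac1{10\log k},\qquad s_{3r}(\Gamma_{\gamma_r})\le\frac{C\sqrt m\log^8k}{kr}.$$

Assume this lemma. Put $r_0=\lceil m\log^2k/k\rceil$, and let $\gamma$ be the product of the $\gamma_r$ over $r=2^ir_0\le m$. There are at most $2\log k$ factors, so $\int\gamma\,d\mu\ge4/5$.

By (7), the first $3r_0$ singular values of $\Gamma_\gamma$ sum to at most $\sqrt{6r_0/k}\le C\sqrt m\log k/k$. Since $\gamma\le\gamma_r$, those with index in $(3r,6r]$ sum to at most $C\sqrt m\log^8k/k$. Hence
$$\|\Gamma_\gamma\|_*\le C\sqrt m\log^9k/k .$$
Together with (8), this proves Proposition 4.

## 4. Proof of Lemma 6

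We first make $Z$ nearly linear in the levels. For each column $j$, we then tilt the distribution of the levels, as in a Riesz product, so as to increase $Z_j$. Boundedness forces the coordinate $z_j$ to be small or to be cancelled by the nonlinear remainder. After conditioning on a few samples from the tilt, the cancelling term has negligible nuclear norm. By Lemma 5, this conditioning loses few dimensions.

Fix
$$h=\lceil5\log k\rceil,\quad D=\lceil20\log^2k\rceil,\quad\Lambda=20h\log k,\quad K=2kh,\quad\eta=\frac{\sqrt{r/m}}{1000\log k}.$$

We need one fact about sampling, based on Hoeffding's orthogonal decomposition of functions of independent variables.

**Lemma 7.** Let $P_1,\dots,P_K$ be probability measures on $\Omega$. Let $\hat P_u$ be the empirical measure of 16 samples from $P_u$, with all samples independent. For $E\subset[K]$ write $P^E=\bigotimes_{u\in E}P_u$. There are numbers $c_E$, $|E|\le h$, depending only on $K$ and $h$, such that $\sum|c_E|\le(2K+1)^h$ and, for every $f:\Omega^K\to\mathbb R$,
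$$\mathbb E\Big(\sum_{|E|\le h}c_E\int f\,d(P^E\otimes\hat P^{E^c})-\int f\,dP^{[K]}\Big)^2\le4^{-h}\|f\|_\infty^2 .$$

*Proof.* Define the $c_E$ by expanding
$$\sum_{|W|\le h}(P-\hat P)^W\otimes\hat P^{W^c}.$$
Then $\sum|c_E|\le\sum_{l\le h}\binom Kl2^l\le(2K+1)^h$.

With $\delta_u=\hat P_u-P_u$, the same signed measure equals
$$\sum_{W\subset[K]} b_W\,\delta^W\otimes P^{W^c},\qquad b_W=\sum_{l\le h}(-1)^l\binom{|W|}l .$$
Here $b_\emptyset=1$, $b_W=0$ for $1\le|W|\le h$, and $|b_W|\le2^{|W|}$.

The integrals $\int f\,d(\delta^W\otimes P^{W^c})$ are orthogonal, because the $\delta_u$ are independent and centred. Let $f_W$ be the Hoeffding component of $f$ indexed by $W$. The integral for $W$ is the average of $f_W$ over $16^{|W|}$ sample tuples, and these terms are pairwise orthogonal. Its second moment is therefore $16^{-|W|}\|f_W\|_2^2$. The mean square error is at most $\sum_{|W|>h}4^{-|W|}\|f_W\|_2^2\le4^{-h}\|f\|_\infty^2$. ∎

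### Step 1. Linearization

Define a Hilbert norm on $\mathbb R^N$ by
$$\|f\|_{\mathcal H}^2=\min\big\{\|u\|_2^2+u_0^2+e^k\|\psi\|^2_{L_2(\nu)}:\ f=A^Tu+u_0\sqrt m\,\mathbf 1+\psi\big\}.$$
Then $\|Z(Y)\|_{\mathcal H}\le2$ and $\|\mathbf 1\|_{\mathcal H}\le m^{-1/2}$.

We use the multiplier device from Pisier's $K$-convexity estimate [P]. By A. A. Markov's inequality, a polynomial $Q$ of degree at most $D$ satisfies $|Q'(0)|\le4D^2\max_{[0,1/2]}|Q|$. By Hahn–Banach, there is a signed measure $\tau$ on $[0,1/2]$, of total variation at most $4D^2$, with $\int Q\,d\tau=Q'(0)$ for all such $Q$.

Let $\mathcal N_\rho$ be the noise operator that keeps each level with probability $\rho$ and otherwise resamples it from $\mu$. It contracts the supremum norm and multiplies Hoeffding components of degree $l$ by $\rho^l$. Thus $Z'=\int\mathcal N_\rho Z\,d\tau(\rho)$ has the form
$$Z'(Y)=\sum_{t=1}^kz(Y_t)+R(Y),$$
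where
$$\|Z'\|_\infty\le4D^2,\qquad\|R\|_\infty\le2k,\qquad\big(\mathbb E_{\mu^k}\|R\|_{\mathcal H}^2\big)^{1/2}\le8D^22^{-D}. \tag{9}$$

### Step 2. Tilting the levels

Let $\mathcal G$ be the set of families $g=(g_j)_{j\le N}$ of odd functions on $\Omega$ with $\|g_j\|_{L_2(\mu)}\le\eta$. For $g\in\mathcal G$, define probability densities with respect to $\mu$ by
$$\pi_j^0=1+|g_j|-\int|g_j|\,d\mu,\qquad\pi_j^1=\pi_j^0+g_j .$$
The density $\pi_j^0$ is even. Both densities satisfy
$$\pi\ge3/4,\qquad\|\pi-1\|_{L_2(\mu)}\le2\eta. \tag{10}$$

Draw $J\sim\nu$ and an independent $H$ uniform on $\{0,\dots,k\}$. Given $(J,H)$, draw independent levels $X_1,\dots,X_k$, with density $\pi_J^1$ for $t\le H$ and $\pi_J^0$ for $t>H$.

To apply (9), we convert $X$ into a sample $Y$ from $\mu^k$. Let $f_t$ be the conditional density of $X_t$ given $X_{<t}$ alone. Put
$$\alpha_t(\omega)=\frac1{\max\{\Lambda,\ f_t(\omega)+f_t(-\omega)\}},\qquad\kappa_t=1-\int\alpha_tf_t\,d\mu\ge\frac12 .$$
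These quantities are functions of the history $X_{<t}$. The function $\alpha_t$ is even, and $\alpha_tf_t\le1$. Also $\Lambda\alpha_t\in[0,1]$, and $\Lambda\alpha_t=1$ outside a set of $\mu$-measure at most $2/\Lambda$.

Using fresh randomness for each $t$, set $Y_t=X_t$ with probability $\alpha_t(X_t)$. Otherwise draw $Y_t$ from the density $(1-\alpha_tf_t)/\kappa_t$. Given $(X_{<t},Y_{<t})$, the density of $Y_t$ is $\alpha_tf_t+(1-\alpha_tf_t)=1$. Hence $Y\sim\mu^k$. Moreover, given $X$, the variable $Y$ is independent of $(J,H)$.

Put $\tilde R(X)=\mathbb E[R(Y)\mid X]$ and $\xi=(k+1)(1_{H=k}-1_{H=0})$. Since $\mathbb E|\xi|=2$,
$$\mathbb E[\xi Z'_J(Y)]\le8D^2. \tag{11}$$

We now compute the left side. Let $T=(T^1,T^0)\in\Omega^{2k}$ have density $(\pi_j^1)^{\otimes k}\otimes(\pi_j^0)^{\otimes k}$ given $J=j$. Write $\mathbb E_j$ for expectation given $J=j$. A superscript $T$ means that the history is $T^1_{<t}$. Inner products are taken in $L_2(\mu)$.

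*The linear term when $X_t$ is kept.* Since $\alpha_tz_j$ is odd and $\pi^0_j$ is even,
$$\mathbb E[\xi\,\alpha_t(X_t)z_J(X_t)]=\mathbb E\langle g_J,\alpha_t^Tz_J\rangle .$$

*The linear term when $X_t$ is replaced.* Define
$$\zeta_t(\omega)=\kappa_t^{-1}\,\mathbb E\big[\xi(1-\alpha_t(X_t))z_J(\omega)\mid X_{<t}\big].$$
This function is odd. Also $|\zeta_t|\le k+1$, because $\kappa_t=\mathbb E[1-\alpha_t(X_t)\mid X_{<t}]$. As $\int z_j\,d\mu=0$, the contribution of this case is
$$-\mathbb E\int\alpha_tf_t\zeta_t\,d\mu=-\mathbb E[(\alpha_t\zeta_t)(X_t)]=-\mathbb P(H\ge t)\,\mathbb E\langle g_J,\alpha_t^T\zeta_t^T\rangle .$$
The last equality follows by conditioning on $(J,H,X_{<t})$ and using that $\alpha_t\zeta_t$ is odd.

*The remainder.* Changing $\pi^0$ to $\pi^1$ one level at a time gives
$$\mathbb E[\xi R_J(Y)]=\mathbb E[\tilde R_J(T^1)-\tilde R_J(T^0)]=\sum_t\mathbb E\big\langle g_J,\tilde R_J(T^1_{<t},\,\cdot\,,T^0_{>t})\big\rangle .$$

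To collect these terms, put
$$\beta(T,\omega)=1-\frac\Lambda k\sum_t\alpha_t^T(\omega),$$
and let $b(T,\omega)\in\mathbb R^N$ be the odd part, in $\omega$, of
$$\frac\Lambda k\sum_t\Big[\tilde R(T^1_{<t},\omega,T^0_{>t})-\mathbb P(H\ge t)\,\alpha_t^T(\omega)\zeta_t^T(\omega)\mathbf 1\Big].$$
Set $\bar\beta_j=\mathbb E_j\beta(T,\cdot)$ and define the odd function
$$\varphi_j=(1-\bar\beta_j)z_j+\mathbb E_jb_j(T,\cdot). \tag{12}$$
Then (11) says that
$$\frac k\Lambda\,\mathbb E\langle g_J,\varphi_J\rangle\le8D^2. \tag{13}$$

For every $T$ we have
$$0\le\beta\le1,\qquad\int\beta(T,\omega)\,d\mu\le2/\Lambda,\qquad\|b\|_\infty\le2k\Lambda+k+1\le k^2. \tag{14}$$

Let $\omega\sim\mu$ be independent of $T$. By (10), the law of $(T^1_{<t},\omega,T^0_{>t})$ is at most $\frac43$ times the law of $X$ given $H=t$. It is therefore at most $2k$ times the law of $X$. By (9) and Jensen's inequality,
$$\Big(\mathbb E\int\|b(T,\omega)\|_{\mathcal H}^2\,d\mu\Big)^{1/2}\le8\Lambda\sqrt{2k}\,D^22^{-D}+\frac{k+1}{\sqrt m}\le e^{-13\log^2k}. \tag{15}$$
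This is where the assumption $\log m\ge\log^3k$ is used.

### Step 3. Choosing the tilt

All spaces above are finite, and every history has positive probability. Hence $\varphi$ depends continuously on $g$. By Brouwer's theorem, the map
$$g\longmapsto\operatorname{Proj}_{\mathcal G}(g+\varphi(g))$$
has a fixed point, where the projection is the nearest-point map in $L_2(\mu)^N$. Fix such a $g$ from now on.

At the fixed point, $g_j$ maximizes $\langle\cdot,\varphi_j\rangle$ over the odd functions of norm at most $\eta$. So $\langle g_j,\varphi_j\rangle=\eta\|\varphi_j\|_{L_2(\mu)}$, and (13) gives
$$\mathbb E\|\varphi_J\|_{L_2(\mu)}\le\frac{8\Lambda D^2}{k\eta}. \tag{16}$$

### Step 4. Expressing $z$ through samples

Let $U=(T_{(1)},\dots,T_{(h)})\in\Omega^K$ consist of copies of $T$ that are independent given $J$. Define
$$F(U,\omega)=b(T_{(h)},\omega)\sum_{l=0}^{h-1}\prod_{i=1}^l\beta(T_{(i)},\omega),\qquad\bar F_j=\mathbb E_jF_j(U,\cdot).$$
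Multiplying (12) by $\Theta_j=\sum_{l<h}\bar\beta_j^{\,l}$, which takes values in $[1,h]$, gives
$$z_j=\Theta_j\varphi_j+\bar\beta_j^{\,h}z_j-\bar F_j. \tag{17}$$

Let $O$ consist of 16 copies of $U$, again independent given $J$. Mutual information is at most the average relative entropy with respect to $\mu^{16K}$. Relative entropy is additive, and is bounded by the $\chi^2$-divergence in each coordinate. So (10) gives
$$\mathcal I(J;O)\le16K\cdot4\eta^2\le\frac{kr}{1000\,m\log k}. \tag{18}$$

Using the first copy of $U$ in $O$, define
$$\gamma(\omega)=\prod_{i=1}^h\big(1-\beta(T_{(i)},\omega)\big).$$
By (14), we always have $\int(1-\gamma)\,d\mu\le2h/\Lambda=1/(10\log k)$. Also, for each $\omega$ and $j$,
$$\mathbb E_j[\gamma^2\bar\beta_j^{\,2h}]\le(1-\bar\beta_j)^h\bar\beta_j^{\,h}\le4^{-h}.$$

Given $J=j$, the $K$ coordinates of $U$ are independent, with laws $P_{j,u}\in\{\pi_j^0\mu,\pi_j^1\mu\}$. The variable $O$ supplies the empirical measures $\hat P_u$. Let $\hat F_j(\omega)$ be the approximation to $\bar F_j(\omega)$ given by Lemma 7 for $f=F_j(\cdot,\omega)$. Since $\|F\|_\infty\le hk^2$, the error
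$$\mathcal E_j=\gamma\,(\bar\beta_j^{\,h}z_j+\hat F_j-\bar F_j)$$
satisfies
$$\big(\mathbb E\|\mathcal E_J\|_{L_2(\mu)}^2\big)^{1/2}\le2^{-h}(1+hk^2)\le1/k. \tag{19}$$
Equation (17) becomes
$$\gamma z_j=\gamma\Theta_j\varphi_j+\mathcal E_j-\gamma\hat F_j. \tag{20}$$

### Step 5. Conditioning on the samples

Let $G$ be the event that
$$\|\varphi_J\|_{L_2(\mu)}\le\frac{80\Lambda D^2}{k\eta}\qquad\text{and}\qquad\nu_O(J)\le e^k\nu(J).$$
By (16), the first condition fails with probability at most $0.1$. Since $\mathbb E\log^+(\nu_O(J)/\nu(J))\le\mathcal I(J;O)+1$, the second fails with probability at most $0.01$ by (18).

Define the random subprobability measure $\nu'(j)=\mathbb P(J=j,\ G\mid O)$, and let $|\nu'|$ be its mass. Then
$$\nu'\le\nu_O,\qquad\nu'\le e^k\nu,\qquad\mathbb P(|\nu'|<1/2)\le0.22 .$$
Apply Lemma 5 to the pair $(O,1_G)$. By (18) and $r\ge m\log^2k/k$,
$$\mathbb E\big[\,|\nu'|\operatorname{def}(\nu'/|\nu'|)\big]\le48\frac{m\log k}k\big(\mathcal I(J;O)+\log2\big)\le\frac r{10},$$
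where the integrand is zero if $\nu'=0$. If $|\nu'|\ge1/2$, then $M(\nu')\succeq\frac12M(\nu'/|\nu'|)$. Hence, with probability at least $0.58$,
$$M(\nu')\text{ has fewer than $r$ eigenvalues below }1/4. \tag{21}$$

Regard functions of $(\omega,j)$ as kernels of operators $L_2(\nu')\to L_2(\mu)$. We claim that $\hat F=\hat F'+\hat F''$, where
$$\mathbb E\big[m^{-1/2}\|\hat F'\|_*+\|\hat F''\|_{\rm HS}\big]\le1/k. \tag{22}$$

Consider the term of $\hat F$ indexed by $E\subset[K]$, where $|E|\le h$. Apart from its coefficient $c_E$, it equals
$$\int\phi_j(x)\,W_j(x,\omega)\,d\mu^E(x),\qquad W(x,\omega)=\int F(x,x',\omega)\,d\hat P^{E^c}(x').$$
Here $\phi_j$ is the density of $P_j^E$, so $\|\phi_j\|_{L_2(\mu^E)}\le(3/2)^h$. The $\mathbb R^N$-valued function $W$ is determined by $O$. Put
$$\Xi^2=\iint\|W(x,\omega)\|^2_{\mathcal H}\,d\mu^E\,d\mu .$$
Jensen's inequality, the bound $\mu^E\le(4/3)^hP_j^E$, and (15) give
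$$\mathbb E\,\Xi^2\le(4/3)^h\,\mathbb E\int\|F(U,\omega)\|_{\mathcal H}^2\,d\mu\le(4/3)^hh^2e^{-26\log^2k}.$$

For each $(x,\omega)$, take the minimizing decomposition $W=A^Tu+u_0\sqrt m\,\mathbf1+\psi$. The first two summands contribute the kernel
$$\big\langle(u,u_0)(\cdot,\omega),\ \phi_j(\cdot)\,(a_j,\sqrt m)\big\rangle_{L_2(\mu^E;\,\mathbb R^{m+1})}.$$
This is a product of two Hilbert–Schmidt operators, so its nuclear norm is at most
$$(3/2)^h\,\Xi\,\Big(\sum_j\nu'(j)(\|a_j\|_2^2+m)\Big)^{1/2}.$$
The sum in parentheses has expectation at most $2m$, because $\mathbb E\nu'\le\nu$ and $M(\nu)=\mathrm{Id}$.

By Cauchy–Schwarz and $\nu'\le e^k\nu$, the contribution of $\psi$ has Hilbert–Schmidt norm at most $(3/2)^h\Xi$.

Summing over $E$, the left side of (22) is at most
$$3h\,2^h(2K+1)^he^{-13\log^2k}\le3h\,k^{2h}e^{-13\log^2k}\le1/k.$$
This proves (22).

### Step 6. The singular value bound

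By (19), (22) and Markov's inequality, we can fix a value of $O$ for which (21) holds and
$$\|\mathcal E\|_{\rm HS}+\|\hat F''\|_{\rm HS}+m^{-1/2}\|\hat F'\|_*\le20/k .$$
This also fixes $\gamma$. Let
$$\mathcal K:L_2(\nu')\oplus L_2(k^{-2}\nu_0)\to L_2(\mu)$$
be the operator with kernel $\gamma(\omega)\langle\bar w(\omega),a_j\rangle$ on each summand. Then $\mathcal K\mathcal K^*=\Gamma_\gamma M(\nu')\Gamma_\gamma^*$.

On the second summand, (7) bounds the Hilbert–Schmidt norm by $2/k$. On the first, (7) and $\nu'\le e^{2k}\nu_0$ show that the kernel differs from $\gamma z$ by at most $e^{-k}$ in Hilbert–Schmidt norm.

Now use (20) and the definition of $G$. They show that $\mathcal K$ is the sum of an operator of nuclear norm at most $20\sqrt m/k$ and an operator of Hilbert–Schmidt norm at most
$$\frac{80h\Lambda D^2}{k\eta}+\frac{23}k\le\frac{C\log^8k}k\sqrt{\frac mr}.$$
Every operator $B$ satisfies $s_r(B)\le\|B\|_*/r$ and $s_r(B)\le\|B\|_{\rm HS}/\sqrt r$. Hence
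$$s_{2r}(\mathcal K)\le\frac{C\sqrt m\log^8k}{kr}.$$

Let $\Pi$ be the spectral projection of $M(\nu')$ onto its eigenvalues that are at least $1/4$. By (21), it has corank less than $r$. Therefore
$$s_{3r}(\Gamma_\gamma)\le s_{2r}(\Gamma_\gamma\Pi)\le2s_{2r}\big(\Gamma_\gamma M(\nu')^{1/2}\big)=2s_{2r}(\mathcal K).$$
Taking $\gamma_r=\gamma$ proves Lemma 6. This completes the proofs of Proposition 4 and Theorems 1–3. ∎
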